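\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{Simon's problem for volume and bridge number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\vol{\mathrm{vol}}
\def\mr{\mathrm{mr}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\HH{\mathbf{H}}
\def\qed{ $\square$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the group of a knot $K$ surjects onto the group of a knot $K'$. We prove that the simplicial volume of $K'$ is at most a universal constant times that of $K$, and that the number of hyperbolic knots $K'$ is bounded in terms of the volume of $K$ alone. No such bound exists for bridge number: groups of knots with at most four bridges surject onto groups of knots of arbitrarily large bridge number and meridional rank.
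\end{abstract}

\section{Introduction}

For a knot $K\subset S^3$, let $E(K)$ be its exterior and $G_K=\pi_1(E(K))$. We write $K\geq K'$ if there is an epimorphism $G_K\to G_{K'}$, with no condition on peripheral subgroups. We denote the bridge number by $b(K)$, and the sum of the volumes of the hyperbolic JSJ pieces of $E(K)$ by $\vol(K)$. The latter is a fixed multiple of the simplicial volume.

Simon's problem \cite[Problem 1.12]{Ki} expresses the expectation that $K\geq K'$ forces $K'$ to be simpler than $K$. His conjecture that only finitely many groups $G_{K'}$ occur for a given $K$ was proved for 2-bridge knots by Boileau, Boyer, Reid and Wang \cite{BBRW}, and in general by Agol and Liu \cite{AL}. His conjecture that genus cannot increase was recently proved by S\'anchez-Peralta \cite{SP}. We are concerned with two further measures of complexity (see \cite{Kit} for a survey of problems about the relation $\geq$).

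\begin{question}\label{question}
Suppose that $K\geq K'$. Is $\vol(K')\leq \vol(K)$? Is $b(K')\leq b(K)$?
\end{question}

The first inequality holds if the epimorphism is induced by a proper map of non-zero degree \cite{Gr}. Both hold if $K$ is a 2-bridge knot \cite{BBRW}. For arbitrary epimorphisms, Agol and Liu bound $\vol(K')$ by $\pi$ times the presentation length of $G_K$. Presentation length, however, is unbounded on families of bounded volume such as the twist knots. To our knowledge it was not known whether $\vol(K')$ is bounded by any function of $\vol(K)$, or $b(K')$ by any function of $b(K)$. We answer both of these questions, and the answers are opposite.

\begin{theorem}\label{volume}
There is a universal constant $C$ such that $\vol(K')\leq C\,\vol(K)$ whenever $K\geq K'$.
\end{theorem}

A volume bound leaves room for infinitely many hyperbolic knots, and the finiteness theorems of \cite{BBRW} and \cite{AL} give bounds that depend on the group $G_K$. We show that for hyperbolic targets, Simon's conjecture holds uniformly over all knots of bounded volume.

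\begin{theorem}\label{count}
There is a universal constant $C'$ with the following property. If $V=\vol(K)>0$, then $G_K$ surjects onto at most $V^{C'V}$ hyperbolic knot groups. More generally, at most $V^{C'V}$ hyperbolic manifolds occur as JSJ pieces of exteriors of knots $K'\leq K$.
\end{theorem}

By \cite[Corollary 1.3]{BBRW}, every non-trivial knot below a hyperbolic 2-bridge knot is again 2-bridge. With two more bridges, all control is lost. Let $\mr(K)\leq b(K)$ denote the meridional rank, the least number of meridians that generate $G_K$.

\begin{theorem}\label{bridge}
For every $n$ there are knots $K\geq K'$ with
$$b(K)\leq 4\qquad\hbox{and}\qquad b(K')\geq \mr(K')\geq n.$$
\end{theorem}

Theorem \ref{bridge} is an immediate consequence of the next two propositions.

\begin{proposition}\label{plat}
A group generated by $k$ conjugate elements is a quotient of the group of a knot with at most $k+1$ bridges. The epimorphism can be chosen to send a meridian to one of these elements.
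\end{proposition}

\begin{proposition}\label{three}
For every even $n\geq 2$ there is a knot $K_n$ with $\mr(K_n)\geq n$ whose group is generated by three conjugate elements.
\end{proposition}

\noindent{\bf Remarks on the theorems:} (1) Theorem \ref{volume} is optimal up to the value of $C$. We do not obtain $C=1$, so the first part of Question \ref{question} remains open in its exact form. Our proof, in which nothing is optimized, gives $C=10^{11}$.

\medskip\noindent
(2) The number in Theorem \ref{count} can be exponential in $V$ (see the end of \S 3.3). Hyperbolicity cannot be dropped, since the torus knot $T(2,n)$ has volume zero and lies above $T(2,d)$ for every divisor $d$ of $n$.

\medskip\noindent
(3) Part (A) of Simon's problem proposed that the number of (meridional) generators drops under a proper epimorphism. The torus knots just mentioned show that it can stay constant. Theorem \ref{bridge} shows that the meridional count can rise by an arbitrary amount.

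\medskip\noindent{\bf A comment on the methods:} The proofs of Theorems \ref{volume} and \ref{count} build on \cite{AL}, from which we take the comparison of volume with the area of a 2-complex (going back to Cooper \cite{Co}) and the notion of Dehn extension. We replace presentation length by a relative version, which Delzant and Potyagailo \cite{DP} compared with volume for hyperbolic manifolds. This version ignores the Margulis tubes and Seifert pieces of $E(K)$, which may be arbitrarily complicated. As a result the targets can contain arbitrarily short geodesics. The main point of Theorem \ref{count} is that the corresponding filling slopes are recovered from $K$ by solving one of a bounded number of linear systems.

Proposition \ref{plat} is a quantitative form of the theorem of Gonz\'alez-Acu\~na \cite{GA} and Johnson \cite{Jo} on quotients of knot groups. Applying that theorem to normal generators other than meridians is a known source of epimorphisms (see \cite{BBRW}, \cite{SWW}). In particular, Cha and Suzuki \cite{CS} generate twist knot groups by three conjugates of such an element. What is new in Proposition \ref{three} is that three conjugates can do the work of arbitrarily many meridians.

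\medskip\noindent{\bf Organization of the paper:} Section 2 constructs the 2-complexes and maps that we use. Theorems \ref{volume} and \ref{count} are proved in Section 3. Propositions \ref{plat} and \ref{three} are proved in Section 4, which can be read independently. Section 5 discusses closed manifolds and some remaining questions.

\section{Preliminaries}

\subsection{Some notation}

All 3-manifolds are orientable, and in Sections 2 and 3 all knots are non-trivial. Let $N$ be a knot exterior. Shrink its hyperbolic JSJ pieces slightly, so that they are disjoint from each other and from $\partial N$. We call the closures of the components of their complement {\em blocks}. Thus a block is a thickened torus or a connected union of Seifert pieces.

\begin{definition}
A subgroup of $\pi_1(N)$ is elementary if it is cyclic (possibly trivial) or is conjugate into the group of a block.
\end{definition}

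A {\em relative complex of size $t$} is a pair $(X,B)$, where $X$ is a finite connected 2-complex whose 2-cells are triangles, $B$ is a subcomplex containing all the vertices, and exactly $t$ triangles of $X$ do not belong to $B$. There is no restriction on the number of cells in $B$. A homomorphism $\pi_1(X)\to\pi_1(N)$ is {\em admissible} if the group of each component of $B$ has elementary image.

We fix $\epsilon=0.05$, so that $2\epsilon$ is a Margulis constant \cite{Me}. The {\em thin part} of a hyperbolic manifold is the set of points lying on an essential loop of length less than $\epsilon$.

\subsection{Standard facts about knot exteriors}

We use the following facts from \cite{JS}; see also \cite[\S 2.5]{AFW} and \cite{Bu}.
\begin{itemize}
\item A non-trivial element of a knot group with non-cyclic centralizer is conjugate into the group of a block.
\item Each JSJ torus of $E(K)$ bounds a knot exterior on the side away from $K$. Hence the JSJ graph is a tree rooted at $\partial E(K)$, and each piece has one {\em outer} boundary torus, the others being {\em inner}.
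\item A Seifert piece is a torus knot exterior, a cable space or a composing space. The fiber of a composing space is a meridian of each of the knot exteriors bounded by its inner tori.
\end{itemize}

\begin{lemma}\label{maximal}
Let $N$ be a knot exterior and $1\neq g\in\pi_1(N)$. There is an elementary subgroup which contains the centralizer of $g$ and every elementary subgroup containing $g$.
\end{lemma}

\noindent{\bf Proof:}~Consider the Bass--Serre tree of the decomposition of $N$ into blocks and hyperbolic pieces. Two distinct edges at a hyperbolic vertex have stabilizers with trivial intersection, so $g$ fixes at most one block vertex. If $g$ fixes such a vertex $v$, then so does its centralizer, and the stabilizer of $v$ is the required subgroup. Otherwise the centralizer of $g$ is cyclic. Every elementary subgroup containing $g$ is then cyclic, and so lies in this centralizer.\qed

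\begin{lemma}\label{blocks}
Let $N$ be a knot exterior. Any homomorphism $G_K\to\pi_1(N)$ maps the group of each block of $E(K)$ to an elementary subgroup.
\end{lemma}

\noindent{\bf Proof:}~By Lemma \ref{maximal}, a subgroup with non-trivial center is elementary. This deals with thickened tori, and with Seifert pieces whose fiber survives. Suppose that the fiber of a Seifert piece is killed. Since $\pi_1(N)$ is torsion-free, the image is trivial for a torus knot exterior and cyclic for a cable space. For a composing space, each inner knot exterior has its meridian killed, and so has trivial image. The inner tori generate the group of the composing space, so it too has trivial image.

Thus every Seifert piece has elementary image. If this image is non-trivial, then so is the image of the outer torus, because that torus normally generates the group of the knot exterior it bounds. Hence the pieces of a block with non-trivial image form a subtree, all of whose edges have non-trivial image. Now apply Lemma \ref{maximal} to these edges one at a time.\qed

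\subsection{Existence of relative complexes of linear size}

\begin{proposition}\label{complex}
Let $C_0=3.1\times 10^{10}$. For every knot $K$ there is a relative complex $(X,B)$ of size at most $C_0\vol(K)$, with $\pi_1(X)\cong G_K$, for which every homomorphism to a knot group is admissible.
\end{proposition}

\noindent{\bf Proof:}~Let $J$ be a hyperbolic piece of $E(K)$, with interior $\HH^3/\Gamma$, and put $r=\epsilon/4$. Choose a maximal $r$-separated set in the thick part. The $r/2$-balls about its points are embedded and disjoint, so it has at most $10^6\vol(J)$ points.

Cover $\HH^3$ by the open $r$-balls about the lifts of these points, together with the tubes and horoballs lying over the thin part. All these sets are convex, so the nerve of the cover is contractible. Comparing volumes, a ball meets at most $124$ other balls. Since $\epsilon+2r<2\epsilon$, it meets at most one tube or horoball. Every simplex of positive dimension has a ball among its vertices, and so has finite, hence trivial, stabilizer. There are at most $\binom{125}{2}10^6\vol(J)$ orbits of triangles.

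In the 2-skeleton of the nerve, equivariantly replace each tube vertex by a line and each horoball vertex by a plane, on which the stabilizer acts freely and cocompactly. Each triangle becomes a hexagon, whose alternate sides are (possibly constant) paths in these vertex spaces. The result is simply connected and $\Gamma$ acts freely on it. The quotient $X_J$ has fundamental group $\Gamma$. Its vertex spaces are points, circles, and one torus for each component of $\partial J$.

Glue the complexes $X_J$ along these tori to 2-skeleta of the blocks of $E(K)$. This gives a complex $X$ with group $G_K$. Let $B$ be the union of the vertex spaces and these 2-skeleta. After triangulating $B$ and enlarging it by elementary expansions, we may assume that each side of a hexagon is a single edge. Cut each hexagon into four triangles. Then $(X,B)$ has size at most $C_0\vol(K)$. The group of a component of $B$ is cyclic or is the group of a block, so admissibility follows from Lemma \ref{blocks}.\qed

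\subsection{Straight maps}

Let $N$ be a knot exterior with at least one hyperbolic piece. In the interior of each hyperbolic piece $J$, with its complete metric, choose a compact core $J^c$ by deleting embedded horoball neighbourhoods of the cusps. Leeb's construction \cite[\S\S 2--3]{Le} gives $N$ a smooth metric of non-positive curvature in which the boundaries of all blocks are totally geodesic. It alters the hyperbolic metrics only far out in the cusps, the blocks being scaled down as needed. We may therefore take the metric to be the hyperbolic one near each $J^c$.

Let $(X,B)$ have size $t$, and let $\varphi:\pi_1(X)\to\pi_1(N)$ be admissible. The image of the group of a component of $B$ preserves a convex subset of the universal cover $\tilde N$, namely a lift of a block or, failing that, a geodesic axis. Send the vertices of $\tilde X$ equivariantly into the corresponding convex sets. Send edges to geodesic segments, and send each triangle to the geodesic cone from one vertex over the opposite side. We call the resulting map $f:X\to N$ {\em straight}. It induces $\varphi$, and it maps each component of $B$ into a block or into a closed geodesic.

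\begin{lemma}\label{area}
The area of the part of $f$ lying in $\bigcup J^c$, counted with multiplicity, is at most $\pi t$.
\end{lemma}

\noindent{\bf Proof:}~Triangles of $B$ contribute nothing. Any other triangle either maps into a geodesic, or is a ruled surface with geodesic sides. In the latter case its intrinsic curvature is non-positive, and is at most $-1$ in $\bigcup J^c$. By the Gauss--Bonnet theorem it contributes at most $\pi$.\qed

\section{Results for volume}

\subsection{Drilling a curve from the target}

Let $J$ be a hyperbolic piece of a knot exterior $N$. Let $\gamma$ be a simple closed curve in the interior of $J$ which represents a loxodromic element of $\pi_1(J)$. Let $U=D^2\times S^1$ be a tubular neighbourhood of $\gamma$, and put $N^\circ=N\setminus\mathrm{int}\,U$.

For $e\geq 1$, form $N^e$ from $N^\circ$ by dividing $\partial U$ by the rotation of $D^2$ of order $e$. Then
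$$\pi_1(N^e)=\pi_1(N^\circ)*_{\pi_1(\partial U)}A,$$
where $A\cong\Z^2$ contains $\pi_1(\partial U)$ with index $e$. This is the {\em Dehn extension} of \cite{AL}. Let $\bar N$ be obtained from $N$ by collapsing each meridian disc of $U$ to a point. The natural map $N^e\to\bar N$ induces an epimorphism onto $\pi_1(\bar N)=\pi_1(N)$.

The following obstruction is modelled on those in \cite{AL}. We give a direct proof of the form that we need.

\begin{proposition}\label{nolift}
Let $G$ be a finitely generated group with $b_1(G)=1$. Then no epimorphism $G\to\pi_1(N)$ factors through $\pi_1(N^e)\to\pi_1(N)$.
\end{proposition}

\noindent{\bf Proof:}~We first locate a hyperbolic piece in $N^\circ$. The manifold $J\setminus\mathrm{int}\,U$ is irreducible with incompressible boundary. Each of its JSJ tori is compressible in $J$. Indeed, otherwise such a torus would be boundary parallel in $J$ with $\gamma$ in the product region, and $\gamma$ would not be loxodromic. So each of these tori, and also $\partial U$, bounds a region in $J$ that is a solid torus or lies in a ball.

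Let $R_1,\ldots,R_q$ be the maximal such regions. They are disjoint, and we may suppose that $U\subset R_1$. Their complement $J_0$ in $J$ is a JSJ piece of $J\setminus\mathrm{int}\,U$. It contains $\partial J$, and $\pi_1(J_0)\to\pi_1(J)$ is onto. If $J_0$ were Seifert fibered, a fiber on $\partial J$ would generate a non-trivial normal cyclic subgroup of $\pi_1(J)$. So $J_0$ is hyperbolic.

Put $\Gamma=\pi_1(N^e)$. Shrink $J_0$ slightly, and split $\Gamma$ along $\partial J_0$ and $\partial U$. The edge groups are isomorphic to $\Z^2$. The vertex groups are $A$ and groups of irreducible 3-manifolds with non-empty boundary. The space $N^e$ is aspherical, and it collapses from $\partial N$ onto a 2-complex, so $\Gamma$ has cohomological dimension $2$. Also $H_2(\Gamma;\Q)=H_2(N^\circ;\Q)$, and in this group
\begin{equation}\label{torus}
[\partial R_1]=\pm[\partial U]\neq 0.
\end{equation}

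Let $H\neq 1$ be any finitely generated subgroup of $\Gamma$, and let $\mathcal T$ be a minimal $H$-invariant subtree of the Bass--Serre tree. Then $\mathcal T/H$ is a finite graph of groups. Its edge groups are subgroups of $\Z^2$, so its vertex groups are finitely generated. By Scott's core theorem \cite{Sc}, a non-trivial vertex group $H_v$ is the group of a compact aspherical 3-manifold whose boundary is non-empty and contains no sphere. Thus $\chi(H_v)\leq 0$, with equality only if this boundary consists of tori. We have
\begin{equation}\label{euler}
1-b_1(H)+b_2(H)=\chi(H)=\sum_{v}\chi(H_v)-\sum_{y}\chi(H_y),
\end{equation}
where $v$ and $y$ run over the vertices and edges of $\mathcal T/H$.

We claim that $\chi(H)\leq 0$, and hence that $b_1(H)\geq 1$. This is clear if $H$ is free. Otherwise, root a spanning tree of $\mathcal T/H$ at a vertex with non-trivial group. The contribution to (\ref{euler}) of each vertex with trivial group is cancelled by that of the edge leading from it towards the root, and all other terms are non-positive. This proves the claim.

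Now suppose that an epimorphism $G\to\pi_1(N)$ factors through $\Gamma$, and let $H$ be the image of $G$ in $\Gamma$. Then $H$ is non-abelian and $b_1(H)=1$. By the claim, $H$ is not a non-trivial free product, so every edge of $\mathcal T$ has non-trivial stabilizer. Equation (\ref{euler}) becomes $b_2(H)=\sum\chi(H_v)$. Hence $b_2(H)=0$, and $\chi(H_v)=0$ for all $v$.

Suppose that $\mathcal T$ has a vertex $v$ lying over $J_0$. The cover of $J_0$ corresponding to $H_v$ has a core with toral boundary. As $J_0$ is hyperbolic, $H_v$ is abelian or has finite index in $\pi_1(J_0)$. In the second case $H$ carries a finite cover of $\partial R_1$, and (\ref{torus}) contradicts $b_2(H)=0$. So $H_v$ is abelian. Two edges of $\mathcal T$ at $v$ would give non-commuting parabolics in $H_v$, so $v$ has valence at most one. By minimality $\mathcal T=\{v\}$, which is impossible because $H$ is non-abelian.

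Thus $\mathcal T$ has no vertex over $J_0$. The image of $H$ in $\pi_1(N)$ is then conjugate into the image of the group of one component of $N\setminus J_0$. This component either is one of the $R_i$, with cyclic image, or is separated from $J$ by an incompressible torus. In neither case does its group surject onto $\pi_1(N)$. This is a contradiction.\qed

\subsection{Proof of Theorem \ref{volume}}

By Proposition \ref{complex}, the next result gives Theorem \ref{volume} with $C=\pi C_0<10^{11}$.

\begin{theorem}\label{relative}
Let $(X,B)$ be a relative complex of size $t$ with $b_1(X)=1$. If there is an admissible epimorphism $\pi_1(X)\to G_{K'}$, then $\vol(K')\leq\pi t$.
\end{theorem}

\noindent{\bf Proof:}~We may assume that $N=E(K')$ has a hyperbolic piece. Choose cores $J^c$ and a straight map $f:X\to N$ inducing the epimorphism. Fix $J$, and put $S=f(X)\cap J^c$ and $\Omega=\mathrm{int}\,J^c\setminus S$.

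By Proposition \ref{nolift} with $e=1$, no loop in $\Omega$ represents a loxodromic element. So the stabilizer of a lift to $\HH^3$ of a component of $\Omega$ is trivial or parabolic, and it fixes a point at infinity. The unit vector field pointing away from that point is invariant and has divergence $2$. In this way we obtain a unit vector field $\xi$ on $\Omega$ with $\mathrm{div}\,\xi=2$.

Let $d$ be the distance to $S\cup\partial J^c$, and put $h_s=\min(1,d/s)$. This function is Lipschitz and vanishes on the frontier of $\Omega$. Therefore
$$2\int_\Omega h_s=-\int_\Omega\langle\nabla h_s,\xi\rangle\leq\frac1s\,\vol\{x\in J^c: d(x)<s\}.$$
The set $S$ is compact and 2-rectifiable, so it has zero volume and its Minkowski content equals its area \cite[3.2.39]{Fe}. Letting $s\to0$ gives
$$2\,\vol(J^c)\leq 2\,\mathrm{area}(S)+\mathrm{area}(\partial J^c).$$
Summing over $J$ and using Lemma \ref{area}, we get
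$$\sum_J\vol(J^c)\leq\pi t+\frac12\sum_J\mathrm{area}(\partial J^c).$$
This holds for every choice of cores. As they exhaust the hyperbolic pieces, the last term tends to zero.\qed

\subsection{Proof of Theorem \ref{count}}

Fix $K$, and fix once and for all a relative complex $(X,B)$ of size $t\leq C_0V$ as in Proposition \ref{complex}. Note that $V>2$ by \cite{CM}. All implied constants below are universal.

Let $\varphi:G_K\to G_{K'}$ be an epimorphism, and let $J$ be a hyperbolic piece of $N=E(K')$. By Theorem \ref{volume}, $\vol(J)=O(V)$. We shall describe $J$ by data that can take only $V^{O(V)}$ values.

\medskip\noindent{\bf Notation:}~Let $U_1^+,\ldots,U_k^+$ be the tubes in the thin part of $J$ that have radius at least $2$. Choose $J^c$ to contain all tubes and the thick part. Choose a straight map $f$ inducing $\varphi$, and let $B'$ be the union of the components of $B$ that map into cores of the $U_i^+$. A tube contains no closed geodesic other than its core. So we may choose $f$ to send every vertex not in $B'$ outside $\bigcup U_i^+$.

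Let $U_i$ be the closed tube obtained by decreasing the radius of $U_i^+$ by $s\in(0,1)$, and put
$$U=\bigcup U_i,\qquad Y=f^{-1}(U),\qquad Z=f^{-1}(\partial U).$$
By Lemma \ref{area}, the coarea formula and Sard's theorem, we can choose $s$ so that $f$ is transverse to $\partial U$ on each cell, and $f|Z$ has length at most $2\pi t$. In particular $Z$ is a finite graph.

Let $J^\circ$ be obtained from $J$ by deleting $\mathrm{int}\,U$ and the cusps of the thin part. Every point of $J^\circ$ is within distance $2$ of the thick part, so the injectivity radius of $J$ has a universal positive lower bound on $J^\circ$. The tubes $U_i$ have radius at least $1$. It follows that the flat tori $\partial U_i$ have systole bounded below and total area $O(V)$. Let $a_i,b_i$ be a shortest basis of the lattice $H_1(\partial U_i;\Z)$. The angle between $a_i$ and $b_i$ lies in $[\pi/3,2\pi/3]$. Hence $k$ and the sum of the lengths of all the $a_i$ and $b_i$ are $O(V)$.

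These bases identify $H_1(\partial U;\Q)$ with $\Q^{2k}$. Let $\mathcal M\subset\Q^{2k}$ be the span of the meridians of the $U_i$.

\medskip
The first lemma is a standard count, as in \cite{BGLM}.

\begin{lemma}\label{thick}
Up to isomorphism, there are $V^{O(V)}$ possibilities for the group $\pi_1(J^\circ)$ together with the conjugacy classes of the pairs $(a_i,b_i)$.
\end{lemma}

\noindent{\bf Proof:}~The boundary of $J^\circ$ has bounded principal curvatures, and its lifts to $\HH^3$ are a definite distance apart. Together with the bound on the injectivity radius, this gives a universal $r>0$ with two properties in the path metric of $J^\circ$. Loops of length at most $10r$ are null-homotopic in $J^\circ$, and balls of radius between $r/2$ and $4r$ have volume bounded above and below.

Take a maximal $r$-separated set, join its points at distance at most $3r$, and fill in all triangles. The resulting complex has fundamental group $\pi_1(J^\circ)$. It is determined by a graph of bounded valence on $O(V)$ vertices, and there are $V^{O(V)}$ such graphs. Each pair $(a_i,b_i)$ is represented by two edge loops at a common vertex, and these loops have total length $O(V)$. They can be chosen in $V^{O(V)}$ ways.\qed

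\begin{lemma}\label{kernel}
Let $\kappa$ be the kernel of $H_1(Z;\Q)\to H_1(Y;\Q)$. Then $f_*(\kappa)=\mathcal M$.
\end{lemma}

\noindent{\bf Proof:}~Write $Y_i$, $Z_i$ and $\kappa_i$ for the parts corresponding to $U_i$. Clearly $f_*(\kappa_i)$ lies in the line spanned by the meridian of $U_i$, so it suffices to show that it is non-zero.

Suppose that $f_*(\kappa_i)=0$. Write $U_i=D^2\times S^1$, and let $\theta\in H^1(Z_i;\Z)$ be the class of the $\partial D^2$-coordinate of $f$. It vanishes on $\kappa_i$, so for some $e\geq1$ the class $e\theta$ extends to an integral class on $Y_i$. Hence the map $Z_i\to(\partial D^2/\Z_e)\times S^1$ extends over $Y_i$, and we may take its second coordinate to be that of $f$. Using $f$ on the rest of $X$, we obtain a map $X\to N^e$, where $N^e$ is formed along the core of $U_i$. This map and $f$ have the same projection to $\bar N$. So $\varphi$ factors through $\pi_1(N^e)$, contrary to Proposition \ref{nolift}.\qed

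\medskip
There is no bound in terms of $V$ on the number of cells of $Y$, because $B$ may be large and an edge of $X$ may cross $U$ many times. Nor do we bound the coordinates of the meridians. Nevertheless we have the following.

\begin{lemma}\label{slopes}
For the fixed pair $(X,B)$, there are $V^{O(V)}$ possibilities for $\mathcal M$.
\end{lemma}

\noindent{\bf Proof:}~On each $\partial U_i$ choose flat closed geodesics in the classes $a_i$ and $b_i$. The parallel translates of either one form a circle whose length is bounded below. Averaging over translates, we can make these geodesics transverse to $f|Z$ and disjoint from the images of the vertices of $Z$, with $O(V)$ crossings in all. Counting crossings with sign gives a cochain $c$ on $Z$ with values in $\Z^{2k}$. It induces $f_*$, and its $\ell^1$-norm is $O(V)$.

Call a component of the preimage of $U$ in an edge of $X$ a {\em segment}, and a component of its preimage in a triangle a {\em patch}. Here cells are considered before any identifications on their boundaries. Orient all segments and patches. The boundary of a patch $P$ consists of a signed sum $\partial'P$ of segments and a chain in $Z$. Let $c(P)$ be the value of $c$ on that chain. The group $H_2(Y,Z;\Q)$ is the kernel of $\partial'$ on the vector space spanned by the patches, and $\kappa$ is its image in $H_1(Z;\Q)$. By Lemma \ref{kernel},
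\begin{equation}\label{system}
\mathcal M=\Big\{\sum_P x_P\,c(P)\ :\ x_P\in\Q,\ \sum_P x_P\,\partial'P=0\Big\}.
\end{equation}

Lifts of the $U_i$ are convex, so a patch meets each side of its triangle in at most one segment. The triangles of $B'$ are patches with $c(P)=0$. Call any other patch {\em special} if it contains a corner of its triangle, or meets all three sides, or has $c(P)\neq0$. Call it {\em ordinary} otherwise.

A triangle of $B\setminus B'$ that meets $Y$ lifts to a geodesic segment, with its corners outside the tubes. Each of its patches meets at most two sides, and $f$ is constant on each arc of $Z$ in it. So these patches are ordinary. In each of the $t$ triangles outside $B$, at most three patches contain a corner, and by planarity at most one meets all three sides. Finally, $\sum_P\|c(P)\|_1=O(V)$. Hence there are $O(V)$ special patches, and the set $\mathcal S$ of segments on their boundaries has $O(V)$ elements.

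Let $R$ be the span of the vectors $\partial'P$ with $P$ ordinary. In (\ref{system}) we may sum over special patches only, provided that we replace the condition by
\begin{equation}\label{reduced}
\sum_{P\ \mathrm{special}}x_P\,\partial'P\in R+\partial C_2(B';\Q).
\end{equation}
No ordinary patch has an edge of $B'$ on its boundary, so the two summands on the right have disjoint supports. Thus (\ref{reduced}) depends on them only through their intersections with $\Q^{\mathcal S}$. After numbering the special patches and the elements of $\mathcal S$, we see that $\mathcal M$ is determined by the following four items.

\begin{enumerate}
\item The vectors $\partial'P$ for special $P$. Each is a signed sum of at most three elements of $\mathcal S$.
\item The vectors $c(P)\in\Z^{2k}$ for special $P$. Their total $\ell^1$-norm is $O(V)$.
\item The subspace $R\cap\Q^{\mathcal S}$. Each non-zero generator of $R$ either kills a segment or identifies two segments up to sign. So this subspace is determined by listing the elements of $\mathcal S$ that vanish modulo $R$, and giving a partition, with signs, of the others.
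\item The subspace $\partial C_2(B';\Q)\cap\Q^{\mathcal S}$. Since $B'$ is a union of components of the fixed complex $B$, this is determined by saying which elements of $\mathcal S$ are whole edges of $B$, and which edges they are. Such an edge is a side of a triangle outside $B$, so there are at most $3t$ candidates.
\end{enumerate}
Each item takes $V^{O(V)}$ values.\qed

\medskip
The subspace $\mathcal M$ determines each meridian $p_ia_i+q_ib_i$ up to sign, and $\pi_1(J)$ is the quotient of $\pi_1(J^\circ)$ by the normal closure of the elements $a_i^{p_i}b_i^{q_i}$. By Lemmas \ref{thick} and \ref{slopes} there are $V^{O(V)}$ possibilities for $\pi_1(J)$. Theorem \ref{count} now follows from Mostow--Prasad rigidity.\qed

\medskip\noindent{\bf Remark:}~Folding maps in the spirit of \cite{ORS} give an exponential lower bound. Let $k\geq5$ be odd, put $n_i=2i+1$, and let $K$ be the pretzel knot
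$$P(n_1,-n_1,n_1,\ \ldots,\ n_k,-n_k,n_k).$$
Place its twist columns in consecutive wedges around an axis. Reflection in the wall between two wedges exchanges the columns $n_i$ and $-n_i$, so any triple $(n_i,-n_i,n_i)$ can be folded onto a single column $n_i$ by a map of degree one. Thus $K$ lies above $2^k$ hyperbolic pretzel knots, which are distinguished by their double branched covers. On the other hand $\vol(K)=O(k)$ by \cite{La}.

\section{Results for 4-bridge knots}

\subsection{Proof of Proposition \ref{plat}}

Let $G$ be generated by conjugate elements $x_1,\ldots,x_k$. The braid group on $2k+2$ strands acts on $G^{2k+2}$, a standard generator replacing adjacent entries $(a,b)$ by $(aba^{-1},a)$. Write
$$[y]=(y,y^{-1},x_1,x_1^{-1},\ldots,x_k,x_k^{-1}).$$
Suppose that a braid takes $[y]$ to $[y']$. Then the labels satisfy the Wirtinger relations of its plat closure, and they define an epimorphism from the group of this link onto $G$. The link has at most $k+1$ bridges. We need to choose the braid so that the link is connected.

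Two adjacent strands labelled $(y,y^{-1})$ can cross a third strand together, either over it or under it. The effects are
$$(y,y^{-1},g)\mapsto(g,y,y^{-1})\qquad\hbox{and}\qquad(y,y^{-1},g)\mapsto(g,\,g^{-1}yg,\,g^{-1}y^{-1}g).$$
So by leading the first pair once around a single strand, we can conjugate $y$ by any $x_j^{\pm1}$ without changing the other labels. Since the $x_j$ generate $G$, there is a pure braid taking $[y]$ to $[y']$ whenever $y$ and $y'$ are conjugate.

Now start with $[x_j]$, and pass the first pair over the intervening strands until it is next to the pair in positions $2j+1$ and $2j+2$. The four labels $x_j,x_j^{-1},x_j,x_j^{-1}$ commute, so a braid on these four strands merely permutes them. Apply a braid that exchanges the first and third strands, and pass the left-hand pair back. This gives a braid $\beta_j$ that fixes $[x_j]$ and induces the transposition $(1,\,2j+1)$.

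Compose $\beta_1,\ldots,\beta_k$, inserting between $\beta_j$ and $\beta_{j+1}$ a pure braid taking $[x_j]$ to $[x_{j+1}]$. The result takes $[x_1]$ to $[x_k]$. Its permutation fixes the even positions and is a single cycle on the odd positions. Hence its plat closure is a knot.\qed

\subsection{Proof of Proposition \ref{three}}

We construct $K_n$ in 1-bridge position with respect to a Heegaard torus. Let $\Lambda\subset\R^2$ be the lattice generated by $\ell=(6,0)$ and $m=(0,6)$, and put $F=\R^2/\Lambda$. Let $\tau_0$ be the oriented polygonal arc with successive vertices
$$(-1,5),\ (-1,8),\ (2,8),\ (2,3),\ (-2,3),\ (-2,-2),\ (1,-2),\ (1,1).$$
Its translates $\tau_v=\tau_0+v$, $v\in\Lambda$, are pairwise disjoint (only $\tau_0\cap\tau_m$ needs checking). So $\tau_0$ projects to an embedded arc $\tau\subset F$. Call its endpoints $z$ and $w$.

Let $g$ and $h$ be the loops in $F\setminus\{z,w\}$ given by the straight segments from $0$ to $\ell$ and from $0$ to $m$. They meet transversely once. Twisting $h$ about $g$ a total of $n$ times gives a simple closed curve $\beta\subset F\setminus\{z,w\}$ representing $g^nh$. Let $\alpha\subset F\setminus\tau$ be a simple closed curve in the homology class $(n-1)\ell+m$.

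Attach solid tori $V_\alpha$ and $V_\beta$ to the two sides of $F$, with meridians $\alpha$ and $\beta$. Since $\alpha\cdot\beta=\pm1$, their union is $S^3$. Let $K_n$ be the union of $\tau$, pushed into $V_\alpha$, and an arc from $w$ to $z$ in $F\setminus\beta$, pushed into $V_\beta$.

\medskip\noindent{\bf The group of $K_n$:}~The complement of the pushed-in arc $\tau$ in a collar $F\times I$ has group $\Lambda*\langle\mu\rangle$, where $\mu$ is a meridian. Write $\Lambda$ multiplicatively in this group. A path in $\R^2$ from $0$ to $v$ that crosses $\tau_{v_1},\ldots,\tau_{v_j}$ with signs $\varepsilon_1,\ldots,\varepsilon_j$ represents
$$(v_1\mu^{\varepsilon_1}v_1^{-1})\cdots(v_j\mu^{\varepsilon_j}v_j^{-1})\,v.$$
The segment for $g$ crosses $\tau_0,\tau_{-m},\tau_\ell,\tau_{\ell-m}$ with signs $+,-,-,+$. The segment for $h$ crosses $\tau_{-m},\tau_0,\tau_m$ with signs $-,+,-$. Putting $\mu_i=m^i\mu m^{-i}$, we obtain
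\begin{align}
g&=\mu_0\,\mu_{-1}^{-1}\,\ell\,\mu_0^{-1}\mu_{-1}=(\mu m^{-1}\mu^{-1})\,m\ell\,(\mu^{-1}m^{-1}\mu)\,m,\label{g}\\
h&=\mu_{-1}^{-1}\,\mu_0\,\mu_1^{-1}\,m=m^{-1}(\mu^{-1}m\mu)\,m\,\mu^{-1}.\label{h}
\end{align}
Adding the rest of $V_\alpha$ imposes the relation $m=\ell^{1-n}$, and adding $V_\beta\setminus K_n$ kills $\beta$. Thus
$$G_{K_n}=\langle\,\ell,\mu\mid g^nh=1\,\rangle,\qquad\hbox{where } m=\ell^{1-n}.$$

\noindent{\bf Three conjugates generate:}~Let $H=\langle\ell,\ \mu\ell\mu^{-1},\ \mu^{-1}\ell\mu\rangle$. Since $m$ is a power of $\ell$, equations (\ref{g}) and (\ref{h}) show that $g$ and $h\mu$ lie in $H$. The relation gives $\mu=g^n(h\mu)\in H$. Hence $H=G_{K_n}$.

\medskip\noindent{\bf Fewer than $n$ meridians do not generate:}~We use the familiar method of sending meridians to transpositions (see for example \cite{BK}). Consider permutations of the set $\Z/(n-1)\sqcup\{p,q\}$, which has $n+1$ elements, composed from right to left. Let $\sigma$ be the cycle $i\mapsto i+1$ on $\Z/(n-1)$, and send
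$$\ell\mapsto(p\ q)\,\sigma,\qquad \mu\mapsto(0\ p).$$
As $n-1$ is odd, $m\mapsto(p\ q)$, and so $\mu_{\pm1}\mapsto(0\ q)$. By (\ref{h}),
$$h\mapsto(0\ q)(0\ p)(0\ q)(p\ q)=1.$$
By (\ref{g}), $g\mapsto\omega\,(p\ q)\,\sigma\,\omega$, where $\omega=(0\ p)(0\ q)$. This permutation is conjugate to
$$\omega^2(p\ q)\,\sigma=(0\ q)(0\ p)(p\ q)\,\sigma=(0\ p)\,\sigma,$$
which is an $n$-cycle. So $g^nh\mapsto1$, and we have defined an action of $G_{K_n}$ on $n+1$ points. The action is transitive, and every meridian acts as a transposition. A connected graph on $n+1$ vertices has at least $n$ edges, so $\mr(K_n)\geq n$.\qed

\medskip
This completes the proof of Theorem \ref{bridge}.

\section{Possible extensions}

For closed hyperbolic manifolds, epimorphisms that factor through a free group can increase volume by an arbitrary factor \cite[Example 1.4]{RWZ}. Our argument shows that this cannot happen for rational homology spheres.

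\begin{theorem}
Let $M$ and $N$ be closed hyperbolic 3-manifolds with $b_1(M)=0$. If $\pi_1(M)$ surjects onto $\pi_1(N)$, then $\vol(N)\leq C\,\vol(M)$.
\end{theorem}

\noindent{\bf Proof:}~The proof of Proposition \ref{complex} gives a relative complex $(X,B)$ for $\pi_1(M)$, of size $t\leq C_0\vol(M)$, in which the components of $B$ have cyclic groups. Let $f:X\to N$ be a straight map inducing the epimorphism. Suppose that $f(X)$ misses a homotopically non-trivial simple closed curve $\gamma$. The exterior of $\gamma$ is irreducible with non-empty boundary. As in \S 3.1, every non-trivial finitely generated subgroup of its group has $b_1\geq1$, which contradicts $b_1(M)=0$. So every component of $N\setminus f(X)$ lifts to $\HH^3$, and the computation of \S 3.2 gives $\vol(N)\leq\pi t$.\qed

\medskip
Returning to knots, we expect that Theorem \ref{volume} holds with $C=1$. For epimorphisms that kill the longitude, the fold of a knot and its mirror image onto the knot suggests more.

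\begin{conjecture}
If an epimorphism $G_K\to G_{K'}$ kills the longitude of $K$, then $\vol(K)\geq2\,\vol(K')$.
\end{conjecture}

For bridge number, \cite{BBRW} and Theorem \ref{bridge} leave one case undecided.

\begin{question}
Is there a bound on $b(K')$ over all pairs $K\geq K'$ with $b(K)=3$?
\end{question}

Finally, one can restrict to epimorphisms that send meridians to meridians, which cannot increase meridional rank. The Cappell--Shaneson conjecture $b=\mr$ \cite[Problem 1.11]{Ki} would imply that they cannot increase bridge number. Proposition \ref{plat} gives a near converse: if they never increase bridge number, then $b(K)\leq\mr(K)+1$ for every knot $K$.

\end{document}
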